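# The size and the number of the $C^*$-norms on $B(H)\otimes B(H)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any two $C^*$-norms differ by a factor of at most $(n+1)/(2\sqrt n)$ on a tensor of rank $n$. In the opposite direction, we construct $2^{2^{\aleph_0}}$ $C^*$-norms on $B(\ell_2)\otimes B(\ell_2)$, the largest possible number. Any two of them already differ in rank 2, and the supremum of their ratio in rank $n$ is at least $\frac12\sqrt{n+2}$. The same bounds hold for the Junge–Pisier constant $\delta_n$, which measures the non-separability of the space $OS_n$ of $n$-dimensional operator spaces. Thus $4\delta_n^2=n+2+O(1/n)$, which answers their question on the asymptotics of $\delta_n$. We also prove that $OS_2$ is not separable.

**Plan.**

0. Introduction and background.
1. An inequality for tensors of rank $n$.
2. Examples in exact $C^*$-algebras.
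3. The size of $OS_n$.
4. The number of $C^*$-norms on $B(H)\otimes B(H)$.

## §0. Introduction and background.

Junge and Pisier [JP] proved that $B(H)\otimes_{\min}B(H)\ne B(H)\otimes_{\max}B(H)$ for $H=\ell_2$. They deduced this from the non-separability, for $n>2$, of the space $OS_n$ of $n$-dimensional operator spaces with the distance $\log d_{cb}$. Here $d_{cb}(E,F)$ is the infimum of $\|v\|_{cb}\|v^{-1}\|_{cb}$ over all isomorphisms $v\colon E\to F$.

Three constants measure these phenomena.

- $\lambda(n)$ is the supremum of $\|t\|_{\max}/\|t\|_{\min}$ over the nonzero $t\in B(H)\otimes B(H)$ of rank at most $n$.
- $\delta_n$ is the infimum of the $\delta$ such that countably many sets $\{E\mid d_{cb}(E,F)<\delta\}$ cover $OS_n$. Thus $OS_n$ is separable iff $\delta_n=1$.
- $e_n$ is the supremum over $E\in OS_n$ of the exactness constant $d_{SK}(E)=\inf\{d_{cb}(E,F)\mid F\subset M_N,\ N\ge1\}$.

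It is shown in [JP, §2 and §4] that
$$cn^{1/8}\le\delta_n\le\lambda(n)\le e_n\le\sqrt n,\tag{0.1}$$
and the exact asymptotic behaviour of $\delta_n$ is left there as a problem. The lower bound was raised to $n/(2\sqrt{n-1})$ through the work of Valette [Va] for special $n$, and of Haagerup and Thorbjørnsen [HT] for all $n$ (see [P2, Chapters 20–22]). This left a factor of about 2 between the two sides, and gave nothing for $n=2$. The possibility that $d_{SK}(E)=\sqrt n$ was studied by Lee [Le].

Put
$$C_n=\frac{n+1}{2\sqrt n}=\frac12\sqrt{n+2+\frac1n},\qquad c_n=\frac12\sqrt{n+2}\quad(n\ge3),$$
and let $c_2>1$ be the numerical constant given by Proposition 2.2. We prove (Theorem 3.2) that
$$c_n\le\delta_n\le\lambda(n)\le e_n\le C_n\qquad\text{for all }n\ge2.\tag{0.2}$$
Both bounds improve the earlier ones for every $n\ge2$, and each of the three constants equals
$$\frac{\sqrt n}2+\frac1{2\sqrt n}+O(n^{-3/2}).$$
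In particular $OS_2$ is not separable. The closest work in low dimension is that of Scherer [Sc] and Harris [Ha], who construct three-dimensional operator systems without the lifting property or exactness.

Ozawa and Pisier [OP] showed that $B(\ell_2)\otimes B(\ell_2)$ has at least $2^{\aleph_0}$ $C^*$-norms. They reached $2^{2^{\aleph_0}}$ when one factor is replaced by $\prod_kM_k$, by using the ideals of that algebra. We obtain $2^{2^{\aleph_0}}$ norms for $B(\ell_2)$ itself, and for every pair of non-nuclear von Neumann algebras (Theorem 4.1 and Corollary 4.3). Moreover, for any two of our norms, the supremum of their ratio in rank $n$ lies between $c_n$ and $C_n$.

We do not determine $\lambda(n)$ exactly for a fixed $n$. Proposition 2.3 shows that $\frac12\sqrt{n+2}$ is the exact constant for tensors whose larger norm is attained at a trace vector. The case $n=2$ shows that this restriction cannot always be dropped.

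We now fix notation and state the background results. An unadorned $\otimes$ is the algebraic tensor product, $\overline A$ is the complex conjugate of $A$, and $\mathrm{tr}$ is the unnormalized trace. For $a_i\in B(H)$ and $b_i\in B(K)$,
$$\Big\|\sum a_i\otimes\overline{b_i}\Big\|_{\min}=\sup\Big|\sum\mathrm{tr}(Z'^*a_iZb_i^*)\Big|,\tag{0.3}$$
where $Z,Z'\colon K\to H$ have Hilbert–Schmidt norm $\|\cdot\|_2$ at most 1. This quantity is symmetric in $(a_i)$ and $(b_i)$.

Let $A$ be a unital $C^*$-algebra with a faithful tracial state $\tau$. For $t=\sum a_i\otimes\overline{b_i}\in A\otimes\overline A$, we write $\|t\|_\tau$ for the norm of $x\mapsto\sum a_ixb_i^*$ on $L_2(\tau)$.

If $L$ is a product of matrix algebras with normalized traces $\tau_m$, and $\mathcal U$ is an ultrafilter, put $I_{\mathcal U}=\{x\in L\mid\lim_{\mathcal U}\tau_m(x_m^*x_m)=0\}$. Then $L/I_{\mathcal U}$ is a finite von Neumann algebra with trace $\tau_{\mathcal U}=\lim_{\mathcal U}\tau_m$. We call $(A,\tau)$ *embeddable* if it has a trace preserving embedding into such an algebra.

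We use two facts about an exact unital $C^*$-algebra $A$. First, let $I\subset L$ be a closed ideal, with approximate unit $(p_\gamma)$ and quotient map $q$. Exactness gives $(L\otimes_{\min}A)/(I\otimes_{\min}A)=(L/I)\otimes_{\min}A$, so that
$$\lim_\gamma\|s((1-p_\gamma)\otimes1)\|_{\min}=\|(q\otimes\mathrm{id})(s)\|_{\min}\qquad(s\in L\otimes A).\tag{0.4}$$
The second fact is Kirchberg's theorem that $A$ is locally reflexive ([Ki]; see [P2, Chapter 18]):

(0.5) *Every complete contraction from a finite dimensional operator space into $A^{**}$ is a pointwise weak\* limit of complete contractions into $A$.*

## §1. An inequality for tensors of rank $n$.

We begin with the bound $\sqrt N$. For $B(H)$ it is contained in (0.1), but we need it for arbitrary algebras.

**Lemma 1.1.** *Let $A,B$ be unital $C^*$-algebras, and let $s\in A\otimes B$ be self-adjoint of rank $N$. Then $\|s\|_{\max}\le\sqrt N\|s\|_{\min}$.*

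**Proof.** The smallest subspace $E\subset A$ with $s\in E\otimes B$ is self-adjoint and has dimension $N$. Choosing a self-adjoint basis of $E$, we can write $s=\sum_1^Na_i\otimes b_i$ with all $a_i,b_i$ self-adjoint.

Let $A$ and $B$ act on a Hilbert space by commuting representations, and let $\xi$ be a unit vector. Let $X$ and $Y$ be the matrices with columns $a_i\xi$ and $b_i\xi$, in an orthonormal basis of the span of these vectors. The matrix $Z=XY^T$ represents $\sum a_i\xi\otimes b_i\xi$, so $\|Z\|_2\le\|s\|_{\min}$.

The $N\times N$ matrix $R=Y^*X$ has entries $\langle b_ia_j\xi,\xi\rangle$, which are real. Hence $R^2=R\overline R=Y^*XY^T\overline X$ has the same nonzero eigenvalues as $XY^T\overline XY^*=Z\overline Z$. If $\mu_1,\dots,\mu_N$ are the eigenvalues of $R$, Weyl's inequality gives
$$\sum|\mu_j|^2\le\|Z\overline Z\|_1\le\|Z\|_2^2.$$
Therefore $|\sum\langle a_ib_i\xi,\xi\rangle|=|\mathrm{tr}R|\le\sqrt N\|s\|_{\min}$. Since $s$ is self-adjoint, this proves the lemma. ∎

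The lemma improves itself when it is applied to Chebyshev polynomials of a tensor. These polynomials serve a similar purpose in the estimate of the diameter of a Ramanujan graph [LPS].

**Theorem 1.2.** *Let $A,B$ be $C^*$-algebras, and let $t\in A\otimes B$ have rank at most $n$. Then*
$$\|t\|_{\max}\le\frac{n+1}{2\sqrt n}\,\|t\|_{\min}.$$

**Proof.** Adjoining units changes neither norm. Assume $\|t\|_{\min}=1$, and write $\|t\|_{\max}=\frac12(\rho+\rho^{-1})$ with $\rho\ge1$. Let $p_k$ be the real polynomial of degree $k$ such that $p_k(\cos^2\omega)=\cos2k\omega$.

The tensor $s=p_k(t^*t)$ is self-adjoint, and its rank is at most
$$1+n^2+\dots+n^{2k}\le(k+1)n^{2k}.$$
Since $|p_k|\le1$ on $[0,1]$, we have $\|s\|_{\min}\le1$. Since $\|t\|_{\max}^2$ belongs to the spectrum of $t^*t$ in $A\otimes_{\max}B$, we also have
$$\|s\|_{\max}\ge p_k(\|t\|_{\max}^2)=\tfrac12(\rho^{2k}+\rho^{-2k}).$$
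Lemma 1.1 now gives $\rho^{2k}\le2\sqrt{k+1}\,n^k$. Letting $k\to\infty$, we obtain $\rho\le\sqrt n$. ∎

## §2. Examples in exact $C^*$-algebras.

In this section we find tensors of rank $n$ for which $\|t\|_\tau/\|t\|_{\min}$ is large. Free Haar unitaries give the ratio $n/(2\sqrt{n-1})$. A row of a free orthogonal matrix does better.

For $n\ge3$, let $A_n$ be the reduced $C^*$-algebra of Wang's free orthogonal quantum group $O_n^+$. It is generated by the self-adjoint entries of a unitary matrix $(u_{ij})_{i,j\le n}$. Its Haar state $\tau$ is a faithful trace, and $(\tau\otimes\tau)\Delta=\tau$ for the coproduct $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$. We need the following results.

(a) $A_n$ is exact [VV].

(b) $(A_n,\tau)$ is embeddable ([BCV] for $n\ge4$, [Ch] for $n=3$).

(c) $\|u_{11}\|=2/\sqrt{n+2}$ [BCZ].

(d) The Weingarten formula [BC] holds:
$$\tau(u_{i_1j_1}\cdots u_{i_{2k}j_{2k}})=\sum_{p,p'}W(p,p')\,\delta_p(i)\,\delta_{p'}(j).$$
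Here $p,p'$ run over the non-crossing pairings of $\{1,\dots,2k\}$, and $W$ is a real symmetric matrix. The symbol $\delta_p(i)$ is 1 if $i$ is constant on each pair of $p$, and 0 otherwise. For $k=1$ one has $W=1/n$.

**Proposition 2.1.** *Let $x_i=u_{1i}$. For every unitary $w\in M_n$,*
$$\Big\|\sum_{i,j}w_{ij}\,x_i\otimes\overline{x_j}\Big\|_{\min}=\frac2{\sqrt{n+2}}.$$
*On the other hand, $\|\sum x_i\otimes\overline{x_i}\|_\tau\ge1$.*

**Proof.** Put $y_j=\sum_iw_{ij}x_i$ and $t=\sum y_j\otimes\overline{x_j}$. Each pair of a non-crossing pairing joins an odd position to an even one. Hence (d) and the unitarity of $w$ give
$$\tau(y_{j_1}^*y_{j_2}\cdots y_{j_{2k-1}}^*y_{j_{2k}})=\tau(x_{j_1}\cdots x_{j_{2k}})=\tau(u_{j_11}\cdots u_{j_{2k}1}),$$
and this number is real. Consequently
$$(\tau\otimes\overline\tau)((t^*t)^k)=\sum_j\tau(u_{1j_1}\cdots u_{1j_{2k}})\,\tau(u_{j_11}\cdots u_{j_{2k}1})=(\tau\otimes\tau)\Delta(u_{11}^{2k})=\tau(u_{11}^{2k}).$$
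A product of faithful states is faithful on the minimal tensor product. Taking $2k$-th roots therefore gives $\|t\|_{\min}=\|u_{11}\|$, and (c) applies. The last assertion follows from $\sum x_i^2=1$. ∎

For $n=2$ the ratio $\frac12\sqrt{n+2}$ equals 1, and a different construction is needed. Let $A_2=M_4(C^*_\lambda(\mathbb F_2))$ with its usual trace. This algebra is exact, and it is embeddable because $\mathbb F_2$ is residually finite. As in the operator system of [Sc], we use diagonal matrices together with one matrix containing the free generators.

**Proposition 2.2.** *There is a tensor $t\in A_2\otimes\overline{A_2}$ of rank 2 such that $c_2:=\|t\|_\tau/\|t\|_{\min}>1$.*

**Proof.** Let $g_{23}$ and $g_{24}$ be the free generators. Put $g_{jk}=e$ for the other pairs $j\le k$, and put $g_{kj}=g_{jk}^{-1}$. Choose distinct $\omega_1,\dots,\omega_4\in(0,\pi/2)$, and let $s_j=\sin\omega_j$. Define
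$$a=\mathrm{diag}(\cos\omega_j),\qquad b=\mathrm{diag}(s_j),\qquad w=\sum_{j\ne k}e_{jk}\otimes\lambda_{g_{jk}},$$
$$t_\varepsilon=a\otimes\overline a+(b+\varepsilon w)\otimes\overline{(b+\varepsilon w)}.$$

Each of the two norms is computed in a representation on a space $\mathbb C^4\otimes\mathbb C^4\otimes K$. Let $U_{jk}$ and $V_{jk}$ be the commuting unitaries on $K$ which represent $\lambda_{g_{jk}}\otimes1$ and $1\otimes\overline{\lambda_{g_{jk}}}$. Write the image of $t_\varepsilon$ as $T=T_0+\varepsilon T_1+\varepsilon^2T_2$. Let $Q$ be the projection onto $\bigoplus_je_j\otimes e_j\otimes K$, which we identify with $K^4$.

On $e_j\otimes e_k\otimes K$ the operator $T_0$ is the scalar $\cos(\omega_j-\omega_k)$. Thus $T_0\ge0$, $T_0Q=Q$, and $1-T_0$ is positive and invertible on $\ker Q$. We also have $QT_1Q=0$. For $\zeta\in K^4$ and $j\ne k$, the $(j,k)$ component of $T_1\zeta$ is $s_kU_{jk}\zeta_k+s_jV_{kj}\zeta_j$.

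Consider the self-adjoint operator
$$D=QT_2Q+QT_1(1-T_0)^{-1}T_1Q$$
on $K^4$, where the inverse is taken on $\ker Q$. We claim that
$$\|T\|=1+\varepsilon^2\max\mathrm{Sp}(D)+o(\varepsilon^2).\tag{2.1}$$
Indeed, fix a real $\nu$. The compression of $1+\varepsilon^2\nu-T$ to $\ker Q$ is $1-T_0+O(\varepsilon)$, and the corresponding Schur complement is $\varepsilon^2(\nu-D)+O(\varepsilon^3)$. So for small $\varepsilon$, the inequality $T\le1+\varepsilon^2\nu$ holds if $\nu>\max\mathrm{Sp}(D)$ and fails if $\nu<\max\mathrm{Sp}(D)$. Since $T\ge-O(\varepsilon)$, (2.1) follows.

The formula for $T_1\zeta$ gives
$$\langle D\zeta,\zeta\rangle=\sum_{j\ne k}\Big(\langle U_{jk}V_{jk}\zeta_k,\zeta_j\rangle+\frac{\|s_kU_{jk}V_{jk}\zeta_k+s_j\zeta_j\|^2}{1-\cos(\omega_j-\omega_k)}\Big).$$
Hence $D=(d_{jk}U_{jk}V_{jk})_{j,k}$, where $(d_{jk})$ is a symmetric scalar matrix with strictly positive entries, the same in both representations. Let $\kappa$ be its Perron eigenvalue, and let $(v_j)$ be a positive eigenvector. For $\zeta_j=v_j\eta_j$ we get
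$$\kappa\|\zeta\|^2-\langle D\zeta,\zeta\rangle=\sum_{j<k}d_{jk}v_jv_k\|\eta_j-U_{jk}V_{jk}\eta_k\|^2.\tag{2.2}$$

For the norm $\|\cdot\|_\tau$ we have $K=\ell_2(\mathbb F_2)$, and every $U_{jk}V_{jk}$ fixes $\delta_e$. So $\max\mathrm{Sp}(D)=\kappa$.

For the minimal norm we have $U_{jk}V_{jk}=\lambda_{g_{jk}}\otimes\lambda_{g_{jk}}$. Suppose that (2.2) tends to 0 along a sequence of unit vectors $\zeta$. The terms with $j=1$ give $\eta_k-\eta_1\to0$, so $\|\eta_1\|$ stays away from 0. The terms $(2,3)$ and $(2,4)$ then show that $\eta_1$ is almost invariant under $\lambda\otimes\lambda$. This representation is a multiple of $\lambda$, and $\mathbb F_2$ is not amenable, so this is impossible. Thus $\max\mathrm{Sp}(D)<\kappa$ in this case.

By (2.1), $\|t_\varepsilon\|_\tau>\|t_\varepsilon\|_{\min}$ for small $\varepsilon>0$. ∎

Suppose that $t=\sum_1^na_i\otimes\overline{b_i}$ satisfies $\|t\|_\tau=\tau(\sum a_ib_i^*)=1$. Then $t$ and $t^*$ fix the vector $1\in L_2(\tau)$, so $\sum a_ib_i^*=\sum b_i^*a_i=1$. The next result shows that Proposition 2.1 is optimal among such tensors. It is an analogue of Pisier's inequality $\|\sum_1^nu_i\otimes\overline{u_i}\|\ge2\sqrt{n-1}$ for unitaries [P3], and it is not used later.

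**Proposition 2.3.** *Let $n\ge2$, and let $a_i,b_i\in B(H)$ satisfy $\sum_1^na_ib_i^*=\sum_1^nb_i^*a_i=1$. Then $\|\sum a_i\otimes\overline{b_i}\|_{\min}\ge2/\sqrt{n+2}$.*

**Proof.** Let $F_0=\mathbb C\xi$ with $\xi\ne0$. Put $F_{k+1}=\sum_ia_iF_k$ for even $k$, and $F_{k+1}=\sum_ib_i^*F_k$ for odd $k$. The relations give $F_k\subset F_{k+2}$.

Order the letters by $a_1>\dots>a_n$ and $b_n^*>\dots>b_1^*$. The relations express $a_1b_1^*$ and $b_n^*a_n$ through shorter or lexicographically smaller words. So $F_k$ is spanned by the images of $\xi$ under the alternating words of lengths $k,k-2,\dots$ which avoid these two subwords, the first letter applied being an $a_i$. The number $m_k$ of such words of length $k$ satisfies $m_0=1$, $m_1=n$ and $m_{k+1}=nm_k-m_{k-1}$. Writing $n=q+q^{-1}$ with $q\ge1$, we obtain
$$d_k:=\dim F_k\le(k+1)^2q^k.$$

Let $P_k$ be the orthogonal projection onto $F_k$, and let $k$ be even and $j$ odd. If $j>k$ then $P_ja_iP_k=a_iP_k$, and if $k>j$ then $P_kb_i^*P_j=b_i^*P_j$. In both cases $\sum_i\mathrm{tr}(P_ja_iP_kb_i^*)=d_{\min(j,k)}$.

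For $0<z<q^{-1/2}$, put $X=\sum_{k\text{ even}}z^kP_k$, $Y=\sum_{k\text{ odd}}z^kP_k$ and $S=\sum_kz^{2k}d_k$. Summing geometric series, we find
$$\sum_i\mathrm{tr}(Ya_iXb_i^*)=\frac{zS}{1-z^2},\qquad\|X\|_2^2+\|Y\|_2^2=\frac{(1+z^2)S}{1-z^2}.$$
By (0.3), the norm is at least $2z/(1+z^2)$. This tends to $2/\sqrt{n+2}$ as $z\to q^{-1/2}$. ∎

## §3. The size of $OS_n$.

From now on $A$ is the infinite minimal tensor product of the algebras $A_n$, $n\ge2$, with the product trace $\tau$. It is separable, exact and embeddable, since these properties pass to minimal tensor products and to closures of increasing unions of sequences of subalgebras. Let $M$ be the von Neumann algebra it generates on $L_2(\tau)$.

Choose finite dimensional subspaces $E_1\subset E_2\subset\cdots$ of $A$, with $1\in E_1$, whose union $\mathcal A$ is a dense $*$-subalgebra containing the elements used in §2. By Propositions 2.1 and 2.2, for each $n\ge2$ there is a tensor $t_n\in\mathcal A\otimes\overline{\mathcal A}$ with
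$$\mathrm{rank}(t_n)\le n,\qquad\|t_n\|_{\min}=1,\qquad\|t_n\|_\tau\ge c_n.$$

We transfer these tensors to matrices. The idea of combining exactness with an embedding into an ultraproduct comes from [P1] and [JP, §1].

**Lemma 3.1.** *There are integers $N_m$ and linear maps $\theta_m\colon\mathcal A\to M_{N_m}$ with the following properties.*

*(i) The map $\theta_m\otimes\mathrm{id}_G$ has norm at most $1+1/m$ on $E_m\otimes_{\min}G$, for $G=\overline{M_m(E_m)}$ and for $G=M_{mN_j}$, $j<m$.*

*(ii) For $a,b\in\mathcal A$ we have $\tau_m(\theta_m(a))\to\tau(a)$, and the matrices*
$$\theta_m(ab)-\theta_m(a)\theta_m(b),\qquad\theta_m(a^*)-\theta_m(a)^*,\qquad\theta_m(1)-1$$
*tend to 0 in the norm of $L_2(\tau_m)$.*

**Proof.** Embed $A$ in $L/I_{\mathcal U}$, and choose a linear lifting $v\colon\mathcal A\to L$. If $(p_\gamma)$ is an approximate unit of $I_{\mathcal U}$, then each $v_\gamma(a)=v(a)(1-p_\gamma)$ is again a lifting.

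Suppose $N_1,\dots,N_{m-1}$ have been chosen. Each of the finitely many spaces $G$ in (i) is a finite dimensional subspace of an exact algebra. By (0.4), the seminorms $s\mapsto\|(v_\gamma\otimes\mathrm{id})(s)\|_{\min}$ converge pointwise to $\|s\|_{\min}$ on $E_m\otimes G$. They are dominated by a single seminorm, so the convergence is uniform on the unit ball.

We can therefore fix $\gamma$ so that every coordinate of $v_\gamma$ satisfies (i). Since $v_\gamma$ is a lifting, one of its coordinates has all the errors in (ii) below $1/m$, for $a,b$ in the unit ball of $E_m$. We take this coordinate as $\theta_m$. ∎

By (i), $\|\theta_m(a)\|\le2\|a\|$ for $a\in E_m$. Furthermore, if $t\in E_r\otimes\overline{E_r}$, then
$$\|(\theta_j\otimes\overline{\theta_m})(t)\|\le(1+1/r)^2\|t\|_{\min}\qquad(j,m\ge r,\ j\ne m).\tag{3.1}$$
To see this, apply (i) first to the map with the smaller index, and then to the other one.

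On the other hand, by (ii), for $x,y,a,b\in\mathcal A$,
$$\tau_m\big(\theta_m(y)^*\theta_m(a)\theta_m(x)\theta_m(b)^*\big)\to\tau(y^*axb^*).$$
With (0.3), this gives
$$\liminf_m\|(\theta_m\otimes\overline{\theta_m})(t)\|\ge\|t\|_\tau.\tag{3.2}$$

Henceforth $L=\prod_mM_{N_m}$. For $\Omega\subset\mathbb N$ and $a\in\mathcal A$, let $a^\Omega\in L$ have coordinates $\theta_m(a)$ for $m\in\Omega$, and 0 elsewhere.

**Theorem 3.2.** *For every $n\ge2$ we have $c_n\le\delta_n\le\lambda(n)\le e_n\le C_n$. In particular, $OS_n$ is non-separable for every $n\ge2$.*

**Proof.** The two middle inequalities are in (0.1).

For the last one, let $B=B(\ell_2)$, let $\mathcal K$ be the ideal of compact operators, and let $E\subset B$ have dimension $n$. By [P1] (see [P2, Chapter 17]), $d_{SK}(E)$ is the norm of the inverse of the natural map
$$(B\otimes_{\min}E)/(\mathcal K\otimes_{\min}E)\to(B/\mathcal K)\otimes_{\min}E.$$
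By [JP, Lemmas 0.7 and 0.8 and the remark between them], the norm on the left is the restriction of a $C^*$-norm on $(B/\mathcal K)\otimes B$. All the tensors involved have rank at most $n$, so Theorem 1.2 gives $d_{SK}(E)\le C_n$.

For the first inequality we use the pigeonhole argument of [V] and [JP, Remark 2.10]. Let $\delta>\delta_n$, and choose $F_1,F_2,\dots\in OS_n$ such that every $E\in OS_n$ satisfies $d_{cb}(E,F_k)<\delta$ for some $k$. Write $t_n=\sum_1^na_i\otimes\overline{b_i}$, and fix $\varepsilon>0$. By (3.1) and (3.2), there is an $r$ such that $a_i,b_i\in E_r$ and, for distinct $j,m\ge r$,
$$\|(\theta_j\otimes\overline{\theta_m})(t_n)\|\le1+\varepsilon,\qquad\|(\theta_m\otimes\overline{\theta_m})(t_n)\|\ge c_n-\varepsilon.$$

For each $\Omega\subset[r,\infty)$, choose an $n$-dimensional space $G_\Omega\subset L$ containing the $a_i^\Omega$. Choose also $v_\Omega\colon G_\Omega\to F_{k(\Omega)}$ with $\|v_\Omega\|_{cb}\le1$ and $\|v_\Omega^{-1}\|_{cb}\le\delta$. There are uncountably many $\Omega$, so we can find $\Omega\ne\Omega'$ with $k(\Omega)=k(\Omega')$ and
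$$2\sum_i\|b_i\|\,\|v_\Omega(a_i^\Omega)-v_{\Omega'}(a_i^{\Omega'})\|<\varepsilon.$$
We may assume that there is an $m\in\Omega\setminus\Omega'$. Then
$$c_n-\varepsilon\le\Big\|\sum a_i^\Omega\otimes\overline{\theta_m(b_i)}\Big\|\le\delta\Big(\Big\|\sum a_i^{\Omega'}\otimes\overline{\theta_m(b_i)}\Big\|+\varepsilon\Big)\le\delta(1+2\varepsilon).$$
Hence $\delta_n\ge c_n$. ∎

Corollary 2.9 of [JP] provides uncountably many spaces at mutual distances greater than $cn^{1/8}$. We can now identify the best possible distance to within $1/(4n)$.

**Theorem 3.3.** *Let $n\ge3$ and $\varepsilon>0$. There is a continuum of spaces in $OS_n$ whose mutual distances $d_{cb}$ exceed $\frac14(n+2)-\varepsilon$. Every uncountable family in $OS_n$ has two members at distance less than $\frac14(n+2+\frac1n)+\varepsilon$.*

**Proof.** The second assertion follows from $\delta_n\le C_n$ and the triangle inequality.

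For the first, let $x_1,\dots,x_n$ be as in Proposition 2.1, so that $\tau(x_ix_j)=\delta_{ij}/n$ by (d). Fix $0<\eta<1$. Choose $r$ with $x_i\in E_r$ and $(1+1/r)^2\le1+\eta$. We also require that, for $m\ge r$, the matrix $\big(n\tau_m(\theta_m(x_i)\theta_m(x_j)^*)\big)_{i,j}$ be within $\eta$ of the identity in operator norm. Then $G_\Omega=\mathrm{span}(x_i^\Omega)$ has dimension $n$ for every nonempty $\Omega\subset[r,\infty)$.

There is a continuum of such sets, none of which contains another. Let $\Omega,\Omega'$ be two of them, and let $v\colon G_\Omega\to G_{\Omega'}$ be an isomorphism. We identify $v$ with its matrix in the given bases. Pick $m\in\Omega'\setminus\Omega$, and a unitary $w$ with $vw\ge0$.

By Proposition 2.1 and (3.1), the tensor $s=\sum w_{ij}x_i^\Omega\otimes\overline{\theta_m(x_j)}$ has norm at most $(1+\eta)/c_n$. Looking at the $m$-th coordinate of its image, we get
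$$\|(v\otimes\mathrm{id})(s)\|\ge\Big|\sum_{i,j}(vw)_{ij}\,\tau_m\big(\theta_m(x_i)\theta_m(x_j)^*\big)\Big|\ge(1-\eta)\frac{\mathrm{tr}|v|}n.$$
The same argument applies to $v^{-1}$, and $\mathrm{tr}|v|\,\mathrm{tr}|v^{-1}|\ge n^2$. Therefore
$$\|v\|_{cb}\|v^{-1}\|_{cb}\ge c_n^2\Big(\frac{1-\eta}{1+\eta}\Big)^2,$$
and it suffices to take $\eta$ small. ∎

## §4. The number of $C^*$-norms on $B(H)\otimes B(H)$.

**Theorem 4.1.** *Let $B_1,B_2$ be $C^*$-algebras, each containing a $C^*$-subalgebra isomorphic to $\prod_kM_k$. There is a family of $2^{2^{\aleph_0}}$ $C^*$-norms on $B_1\otimes B_2$ such that, for any two distinct members $\alpha,\beta$ and every $n\ge2$,*
$$c_n\le\sup\Big\{\frac{\alpha(s)}{\beta(s)}\ \Big|\ s\ne0,\ \mathrm{rank}(s)\le n\Big\}\le C_n.$$

As in [OP, §2], the norms are indexed by ultrafilters, and they are tested on tensors supported by disjoint sets of coordinates. In [OP], the representation attached to an ultrafilter annihilates everything supported by a set outside that ultrafilter. This is impossible on $B(\ell_2)$, where $\mathcal K$ is the only nontrivial closed ideal. Part (ii) of Lemma 4.2 is the substitute.

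Since $\overline{B_2}$ satisfies the same hypothesis as $B_2$, we may work on $B_1\otimes\overline{B_2}$. Both $B_1$ and $B_2$ contain $L$, possibly non-unitally, and our test tensors lie in $L\otimes\overline L$. Since $C^*$-norms restrict to subalgebras, we may assume $B_i=B(H_i)\supset L$. The unit of $M_{N_m}$ acts on $H_1$ as a nonzero projection. So there are isometries $V_m\colon\mathbb C^{N_m}\to H_1$ with $xV_m=V_mx_m$ for all $x=(x_m)\in L$.

Let $\mathcal U$ be a free ultrafilter on $\mathbb N$, and let $q_{\mathcal U}\colon L\to L/I_{\mathcal U}$ be the quotient map. By Lemma 3.1(ii), $a\mapsto q_{\mathcal U}(a^{\mathbb N})$ is a unital trace preserving $*$-homomorphism on $\mathcal A$. It therefore extends to a normal embedding $M\subset L/I_{\mathcal U}$. Let $\mathbb E_{\mathcal U}$ be the trace preserving conditional expectation onto $M$. We define a unital completely positive map
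$$\Phi_{\mathcal U}\colon B_1\to M,\qquad\Phi_{\mathcal U}(x)=\mathbb E_{\mathcal U}\,q_{\mathcal U}\big((V_m^*xV_m)_m\big).$$

Fix a free ultrafilter $\mathcal V$ containing the odd integers, and define $\Psi\colon B_2\to M$ from $\mathcal V$ in the same way. Unital completely positive maps tensorize for the maximal norm, so
$$\varphi_{\mathcal U}(x\otimes\overline y)=\tau\big(\Phi_{\mathcal U}(x)\Psi(y)^*\big)$$
defines a state on $B_1\otimes_{\max}\overline{B_2}$. Let $\pi_{\mathcal U}$ be its GNS representation. Then
$$\|s\|_{\mathcal U}=\max\{\|s\|_{\min},\|\pi_{\mathcal U}(s)\|\}$$
is a $C^*$-norm.

**Lemma 4.2.** *Let $t=\sum a_i\otimes\overline{b_i}\in\mathcal A\otimes\overline{\mathcal A}$. Let $\Omega\subset\mathbb N$ be infinite, let $\Omega'\in\mathcal V$, and put $s=\sum a_i^\Omega\otimes\overline{b_i^{\Omega'}}$.*

*(i) If $\Omega\in\mathcal U$, then $\|s\|_{\mathcal U}\ge\|t\|_\tau$.*

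*(ii) If $\Omega\notin\mathcal U$, then $\|s\|_{\mathcal U}=\|s\|_{\min}$.*

**Proof.** (i) For $x,y\in\mathcal A$, put $z=x^\Omega\otimes1$ and $z'=y^\Omega\otimes1$. Then
$$\varphi_{\mathcal U}(z^*z)=\tau(x^*x),\qquad\varphi_{\mathcal U}(z'^*z')=\tau(y^*y),\qquad\varphi_{\mathcal U}(z'^*sz)=\sum\tau(y^*a_ixb_i^*).$$
The assertion follows because $\mathcal A$ is dense in $L_2(\tau)$.

(ii) Put $f_i=b_i^{\Omega'}$ and $F=\mathrm{span}(f_i)\subset B_2$. We first prove an estimate for matrices. Let $v\colon F\to M_k(\mathcal A)$ be a complete contraction, and let
$$d_{i,m}=(\mathrm{id}_{M_k}\otimes\theta_m)(v(f_i)).$$
We claim that, for all sufficiently large $m\notin\Omega$,
$$\Big\|\sum_ia_i^\Omega\otimes\overline{d_{i,m}}\Big\|_{\min}\le(1+1/m)^2\|s\|_{\min}.\tag{4.1}$$

Take $m\ge k$ so large that $a_i\in E_m$ and $v(f_i)\in M_k(E_m)$. We estimate each coordinate $j\in\Omega$ by Lemma 3.1(i). If $j<m$, then
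$$\Big\|\sum\theta_j(a_i)\otimes\overline{d_{i,m}}\Big\|\le(1+\tfrac1m)\Big\|\sum\theta_j(a_i)\otimes\overline{v(f_i)}\Big\|\le(1+\tfrac1m)\|s\|_{\min}.$$
If $j>m$, then
$$\Big\|\sum\theta_j(a_i)\otimes\overline{d_{i,m}}\Big\|\le(1+\tfrac1j)\Big\|\sum a_i\otimes\overline{d_{i,m}}\Big\|\le(1+\tfrac1m)^2\Big\|\sum a_i\otimes\overline{v(f_i)}\Big\|_{\min}.$$
The last tensor is $(q_{\mathcal W}\otimes\overline v)(s)$, for any free ultrafilter $\mathcal W$ containing $\Omega$. So its norm is at most $\|s\|_{\min}$, and (4.1) is proved.

Now take arbitrary $z,z'\in B_1\otimes\overline{B_2}$. We must show that
$$|\varphi_{\mathcal U}(z'^*sz)|\le\|s\|_{\min}\,\varphi_{\mathcal U}(z^*z)^{1/2}\varphi_{\mathcal U}(z'^*z')^{1/2}.\tag{4.2}$$
Allowing zero terms, write $z=\sum_{p=1}^kx_p\otimes\overline{y_p}$ and $z'=\sum_{p=1}^kx'_p\otimes\overline{y_p}$. Define operators from $\mathbb C^k\otimes\mathbb C^{N_m}$ to $H_1$ by
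$$X_m=[x_1V_m,\dots,x_kV_m],\qquad X'_m=[x'_1V_m,\dots,x'_kV_m].$$
For $x\in B_1$, let $\Xi(x)\in M_k(L/I_{\mathcal U})$ be the class of $(X_m'^*xX_m)_m$. For $y\in B_2$, let $\Theta(y)=(\Psi(y_p^*yy_q))_{p,q}\in M_k(M)$. Since $\mathbb E_{\mathcal U}$ is the trace preserving expectation onto $M$,
$$\varphi_{\mathcal U}(z'^*(x\otimes\overline y)z)=(\mathrm{tr}\otimes\tau_{\mathcal U})\big(\Xi(x)\Theta(y)^*\big).\tag{4.3}$$

Fix $\varepsilon>0$, and put $h=(\Theta(1)+\varepsilon)^{1/2}$. The map $\Theta$ is completely positive, so $v_0=h^{-1}\Theta(\cdot)h^{-1}$ restricts to a complete contraction $F\to M_k(M)$. For a linear map $v\colon F\to M_k(M)$, set
$$\ell(v)=\sum_i(\mathrm{tr}\otimes\tau_{\mathcal U})\big(h\,\Xi(a_i^\Omega)\,h\,v(f_i)^*\big).$$
By (4.3), $\varphi_{\mathcal U}(z'^*sz)=\ell(v_0)$.

Represent $h$ by a bounded sequence of self-adjoint matrices $h_m\in M_k(M_{N_m})$. Put $Z_m=X_mh_m$ and $Z'_m=X'_mh_m$. If $v$ is a complete contraction into $M_k(\mathcal A)$, then
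$$\ell(v)=\lim_{\mathcal U}N_m^{-1}\sum_i\mathrm{tr}(Z_m'^*a_i^\Omega Z_md_{i,m}^*).$$
The complement of $\Omega$ belongs to $\mathcal U$. Hence (0.3) and (4.1) give
$$|\ell(v)|\le\|s\|_{\min}\lim_{\mathcal U}N_m^{-1}\|Z_m\|_2\|Z'_m\|_2.\tag{4.4}$$

The algebra $M_k(A)$ is exact, and $M_k(M)$ is a direct summand of its bidual. By (0.5), $v_0$ is a pointwise weak\* limit in $M_k(M)$ of complete contractions $F\to M_k(A)$. After a small perturbation on a basis of $F$ and a rescaling, these maps take values in $M_k(\mathcal A)$. Since $\ell$ is continuous for pointwise weak\* convergence, (4.4) holds for $v_0$.

Finally, (4.3) with $z'=z$ and $x=y=1$ gives
$$\lim_{\mathcal U}N_m^{-1}\|Z_m\|_2^2=\varphi_{\mathcal U}(z^*z)+\varepsilon\sum_p\tau(\Phi_{\mathcal U}(x_p^*x_p)),$$
and similarly for $Z'_m$. Letting $\varepsilon\to0$ proves (4.2). ∎

**Proof of Theorem 4.1.** The upper bound is Theorem 1.2. For the lower bound, let $\mathcal U$ range over the free ultrafilters containing the even integers. There are $2^{2^{\aleph_0}}$ of these.

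Let $\mathcal U\ne\mathcal U'$ be two of them, and take $r$ with $t_n\in E_r\otimes\overline{E_r}$. Choose $\Omega\in\mathcal U\setminus\mathcal U'$ consisting of even integers $\ge r$, and let $\Omega'$ be the set of odd integers $\ge r$. The tensor $s$ associated with $t_n$ in Lemma 4.2 has rank at most $n$. Since $\Omega$ and $\Omega'$ are disjoint, that lemma and (3.1) give
$$\|s\|_{\mathcal U}\ge c_n,\qquad\|s\|_{\mathcal U'}=\|s\|_{\min}\le(1+1/r)^2.$$
Now let $r\to\infty$. As $c_n>1$, the norms are in particular distinct. ∎

**Corollary 4.3.** *Let $B_1,B_2$ be von Neumann algebras on separable Hilbert spaces. The number of $C^*$-norms on $B_1\otimes B_2$ is 1 if one of them is nuclear, and exactly $2^{2^{\aleph_0}}$ otherwise. In particular, it is $2^{2^{\aleph_0}}$ for $B(\ell_2)\otimes B(\ell_2)$.*

**Proof.** A non-nuclear von Neumann algebra contains $\prod_kM_k$ by [W, Corollary 1.9], so Theorem 4.1 applies. Conversely, $B_1\otimes B_2$ has cardinality $2^{\aleph_0}$, so it carries only $2^{2^{\aleph_0}}$ real valued functions. ∎

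## References

[BC] T. Banica and B. Collins. Integration over compact quantum groups. Publ. RIMS 43 (2007) 277–302.

[BCZ] T. Banica, B. Collins and P. Zinn-Justin. Spectral analysis of the free orthogonal matrix. Int. Math. Res. Not. (2009). arXiv:0901.1918.

[BCV] M. Brannan, B. Collins and R. Vergnioux. The Connes embedding property for quantum group von Neumann algebras. Trans. Amer. Math. Soc. 369 (2017). arXiv:1412.7788.

[Ch] A. Chirvasitu. Topological generation results for free unitary and orthogonal groups. Internat. J. Math. 31 (2020). arXiv:1904.03974.

[HT] U. Haagerup and S. Thorbjørnsen. Random matrices and $K$-theory for exact $C^*$-algebras. Doc. Math. 4 (1999) 341–450.

[Ha] S. J. Harris. Ubiquity of counterexamples to the Smith–Ward problem. arXiv:2607.11001.

[JP] M. Junge and G. Pisier. Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$. Geom. Funct. Anal. 5 (1995) 329–363.

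[Ki] E. Kirchberg. On subalgebras of the CAR-algebra. J. Funct. Anal. 129 (1995) 35–63.

[Le] H. H. Lee. Extremal cases of exactness constant and completely bounded projection constant. arXiv:math/0502335.

[LPS] A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. Combinatorica 8 (1988) 261–277.

[OP] N. Ozawa and G. Pisier. A continuum of $C^*$-norms on $B(H)\otimes B(H)$ and related tensor products. Glasgow Math. J. 58 (2016). arXiv:1404.7088.

[P1] G. Pisier. Exact operator spaces. Astérisque 232 (1995) 159–186.

[P2] G. Pisier. Introduction to Operator Space Theory. Cambridge University Press, 2003.

[P3] G. Pisier. Quadratic forms in unitary operators. Linear Algebra Appl. 267 (1997) 125–137.

[Sc] M. Scherer. A three-dimensional operator system without the Smith–Ward property. arXiv:2607.04274.

[VV] S. Vaes and R. Vergnioux. The boundary of universal discrete quantum groups, exactness, and factoriality. Duke Math. J. 140 (2007) 35–84.

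[Va] A. Valette. An application of Ramanujan graphs to $C^*$-algebra tensor products. Discrete Math. 167/168 (1997) 597–603.

[V] D. Voiculescu. Property T and approximation of operators. Bull. London Math. Soc. 22 (1990) 25–30.

[W] S. Wassermann. On tensor products of certain group $C^*$-algebras. J. Funct. Anal. 23 (1976) 239–254.
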